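\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=24mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\DD}{\mathbb D}
\newcommand{\sR}{\mathsf R}
\newcommand{\sr}{\mathsf r}
\newcommand{\sY}{\mathsf Y}
\newcommand{\bo}{\bar\omega}
\allowdisplaybreaks
\title[Exact amplitudes in critical percolation]{Exact amplitudes for critical site percolation on the triangular lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
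We determine the asymptotics of the one-arm probability and the two-point function of critical site percolation on the triangular lattice, including the lattice-dependent constants. They are $C_1R^{-5/48}$ and $C_2|x|^{-5/24}$, where $C_1\approx0.5541$ and $C_2\approx0.2507$ are given in closed form. On a cylinder, the generating function of the loops around a site is expressed through a determinant with real zeros. We locate its small zeros by means of a Lam\'e equation, and an exact product identity shows that the other zeros are negligible. This gives the amplitude on the cylinder. Known universal ratios for $\mathrm{CLE}_6$ then transfer it to the plane.
\end{abstract}
\maketitle

\section{Introduction}
Critical site percolation on the triangular lattice has a conformally invariant scaling limit \cite{Sm,CN}, from which its exponents can be computed. Lawler, Schramm and Werner \cite{LSW} proved that the origin is connected to distance $R$ with probability $R^{-5/48+o(1)}$. Schramm asked for arm estimates that are sharp up to constants \cite[Problem~3.1]{Sch}. Du, Gao, Li and Zhuang \cite{DGLZ} obtained sharp estimates for half-plane events and for polychromatic events in the plane; the one-arm event in the plane is not among them. Camia \cite{Ca} showed that connection probabilities converge after division by powers of the one-arm probability, and Ang, Cai, Sun and Wu \cite{ACSW} computed the universal three-point ratio. These results leave the normalization itself unknown. We evaluate it.

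The constant in question depends on the lattice, so it cannot be read from the scaling limit. For the critical Ising model the corresponding constant was found by Wu \cite{Wu} from a Toeplitz determinant. For percolation we prove
\[
 \PP(0\leftrightarrow x)\sim C_2|x|^{-5/24},\qquad C_2\approx0.2507,
\]
with $C_2$ given in Theorem~\ref{thm:main}. The same theorem gives the one-arm amplitude, and Corollary~\ref{cor:three} gives the three-point amplitude. We know of no earlier evaluation of these numbers. We do not give a rate of convergence.

The closest exact results concern strips and cylinders. For bond percolation on the square lattice, Mitra and Nienhuis \cite{MN} conjectured that the loops around a point of a cylinder are counted by the characteristic polynomial of the Pascal matrix, and Mitra \cite{Mi} predicted its asymptotics. Zhou \cite{Zh} used an exact strip observable to study the half-plane one-arm probability of that model. Site percolation corresponds instead to the dilute $O(1)$ loop model \cite{FN,MKP}, whose ground state on a strip was studied by Garbali and Nienhuis \cite{GN1,GN2}. We use the local relations of these papers and the interpolation method of Di Francesco and Zinn-Justin \cite{DZ}. The degree bound required by that method is proved here.

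The proof has an algebraic, an analytic and a probabilistic part. The first expresses the loop count on a cylinder of circumference $L$ through a polynomial with zeros $0,-\tau_1,\ldots,-\tau_{L-1}$. The second studies these zeros through a functional equation involving two matrices of orders two and three. We realize the matrices as symmetries of a Lam\'e equation on the hexagonal torus, which solves the functional equation exactly near $0$ and $\infty$. Matching the two solutions produces zeros at explicit positions. The third part compares the cylinder with the plane.

The matching argument only shows that certain small zeros exist. All the others are controlled by the identity
\[
 \prod_{j=1}^{L-1}\frac{\tau_j}{1+\tau_j}=\frac1{L^2}.
\]
The zeros that we construct already contribute $(1+o(1))L^{-2}$ to this product. Since every factor is less than one, the remaining zeros cannot affect the asymptotics.

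Section~\ref{sec:results} states the results. Section~\ref{sec:det} treats the determinant, and Section~\ref{sec:loop} relates it to percolation. Sections~\ref{sec:lame} and \ref{sec:sum} locate the zeros and sum over them. Section~\ref{sec:plane} passes to the plane; the scaling limit is used only there and in Corollary~\ref{cor:three}.

\section{The connection probabilities and their amplitudes}\label{sec:results}
Put $\omega=e^{i\pi/3}$. Each site of $\mathbb T=\mathbb Z+\omega\mathbb Z$ is open or closed with probability $1/2$, independently. We write $x\leftrightarrow y$ if a path of open sites, including its endpoints, joins $x$ to $y$. Let $\pi_1(R)$ be the probability that $0\leftrightarrow y$ for some $|y|\ge R$.

Let $G$ be the Barnes function, so that $G(x+1)=\Gamma(x)G(x)$. Define integers $k_m$ by
\begin{equation}\label{eq:km}
 \sum_mk_mX^m=(1+X^6)(X+2X^3+3X^5-2X^6+2X^7),
\end{equation}
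and set
\begin{gather}
 \Xi(\theta)=\frac1{\cos\pi\theta}\prod_m
 \left[G\Bigl(\frac{m+6}{12}+\theta\Bigr)G\Bigl(\frac{m+6}{12}-\theta\Bigr)\right]^{k_m},
 \qquad \kappa=\frac{2^{5/3}\pi}{\sqrt3\,\Gamma(1/3)^3},\label{eq:Xi}\\
 C_0=\Bigl(\frac12+\frac1{\sqrt6}\Bigr)\frac{\Xi(1/8)}{\Xi(1/12)}\,\kappa^{-5/48},\label{eq:C0}\\
 \mathcal I=\int_0^\infty
 \frac{\cosh8t-2\cosh7t+\cosh6t+\cosh4t-4\cosh3t+5\cosh2t-2\cosh t}{2t\sinh4t\,\sinh6t}\,dt.\label{eq:I}
\end{gather}

\begin{theorem}\label{thm:main}
As $R\to\infty$, and as $x\to\infty$ in $\mathbb T$,
\[
 \pi_1(R)\sim C_1R^{-5/48},\qquad \PP(0\leftrightarrow x)\sim C_2|x|^{-5/24},
\]
where
\[
 C_2=\tfrac12(2\pi)^{-5/24}e^{-\mathcal I}C_0^2,\qquad C_1=(3/2)^{1/4}\sqrt{C_2}.
\]
\end{theorem}
Numerically, $C_0\approx0.9062$, $\mathcal I\approx0.1105$, $C_1\approx0.5541$ and $C_2\approx0.2507$.

The lattice-dependent factor $C_0$ comes from the cylinder $\mathbb T/L\mathbb Z$. The interfaces between open and closed sites form disjoint loops on its dual lattice. Let $N_L$ be the number of contractible loops that surround the origin. Then $N_L=0$ exactly when the monochromatic cluster of the origin contains a noncontractible circuit. Put
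\begin{equation}\label{eq:eta}
 \eta(\theta)=\frac12+\frac{\cos2\pi\theta}{\sqrt3}.
\end{equation}

\begin{theorem}\label{thm:cyl}
For $0\le\theta<1/4$ and $w=2\cos4\pi\theta$, as $L\to\infty$,
\[
 \EE\,w^{N_L}\sim\eta(\theta)\frac{\Xi(\theta)}{\Xi(1/12)}(\kappa L)^{1/12-12\theta^2}.
\]
In particular, $\theta=1/8$ gives $\PP(N_L=0)\sim C_0L^{-5/48}$.
\end{theorem}

\begin{corollary}\label{cor:three}
Fix distinct $z_1,z_2,z_3\in\mathbb C$ and sites $x_i=Rz_i+O(1)$. As $R\to\infty$,
\[
 \PP(x_1\leftrightarrow x_2\leftrightarrow x_3)\sim
 R^{\rm perc}\,C_2^{3/2}\prod_{i<j}|x_i-x_j|^{-5/48},
\]
where $R^{\rm perc}\approx1.02201$ is the Delfino--Viti constant of \cite[Theorem~1.1]{ACSW}.
\end{corollary}
\begin{proof}
By \cite{Ca} and the cited theorem, the left side divided by $\prod_{i<j}\PP(x_i\leftrightarrow x_j)^{1/2}$ tends to $R^{\rm perc}$. Now apply Theorem~\ref{thm:main}.
\end{proof}

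\section{A block determinant and its identities}\label{sec:det}
Let $n=L-1$ and $\phi(x)=\prod_{i=1}^L(1+z_ix)=\sum e_kx^k$. Define
\begin{equation}\label{eq:F}
 D_c=(e_{3j-2i+c})_{j,i=1}^n,\qquad
 F_L(z;\eta)=\eta\det\begin{pmatrix}\eta D_0&(\eta-1)D_{-1}\\D_1&D_0\end{pmatrix},
\end{equation}
with $F_1=\eta$. Determinants of the type $\det D_0$ occur as normalizations in \cite{GN2}. The polynomial $F_L$ is symmetric and homogeneous of degree $L(L-1)$ in $z$, and has degree at most $2L-2$ in each $z_i$. We write $F_L(\eta)$ for its value at $z_1=\cdots=z_L=1$.

The block matrix has the following meaning. Let $r$ be a polynomial of degree less than $2n$, with even part $r_0$ and odd part $r_1$. Let $[p]_m$ be the sum of the terms of $p$ whose exponents are congruent to $m$ modulo $3$. Then the block matrix represents
\begin{equation}\label{eq:map}
 r\longmapsto[\phi\cdot(\eta r_0+(\eta-1)r_1)]_1+[\phi\cdot(r_0+r_1)]_2
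\end{equation}
in the bases $(x^{2i-2};x^{2i-1})$ and $(x^{3j-2};x^{3j-1})$.

\begin{lemma}\label{lem:Frec}
For $L\ge2$,
\begin{align}
 F_L(0,z_2,\ldots,z_L;\eta)&=\eta\prod_{k\ge2}z_k^2\;F_{L-1}(z_2,\ldots,z_L;\eta),\label{eq:F0}\\
 F_L(\bo z,\omega z,z_3,\ldots,z_L;\eta)&=z^2\prod_{k\ge3}(z+z_k)^2\;F_{L-1}(z,z_3,\ldots,z_L;\eta).\label{eq:Ffus}
\end{align}
\end{lemma}
\begin{proof}
If $e_L=0$, the row of $x^{3n-1}$ has the single nonzero entry $e_n$, on the diagonal. After deleting that row and column, the row of $x^{3n-2}$ has the single entry $\eta e_n$, again on the diagonal. This proves \eqref{eq:F0}.

For \eqref{eq:Ffus} take $z=1$ by homogeneity. Put $\chi=\prod_{k\ge3}(1+z_kx)$ and $\tilde\phi=(1+x)\chi$. Then $(1-x^2)\phi=(1-x^3)\tilde\phi$. Hence \eqref{eq:map} sends multiples of $1-x^2$ to multiples of $1-x^3$, and acts on the cofactors as the map for $\tilde\phi$. On the two-dimensional quotients, use the values of the two components at $x=1$ as coordinates. Since $\phi(\omega^{\pm2})=0$, we have $[\phi]_m(1)=\chi(1)$ for every $m$. The quotient map is therefore $\chi(1)\bigl(\begin{smallmatrix}\eta&\eta-1\\1&1\end{smallmatrix}\bigr)$, with determinant $\chi(1)^2$. The changes of basis in the source and target have the same matrix, so they cancel.
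\end{proof}

\begin{lemma}\label{lem:real}
We have $F_L(1)>0$, and there are $\tau_1,\ldots,\tau_n>0$ such that
\begin{equation}\label{eq:sumrule}
 \frac{F_L(\eta)}{F_L(1)}=\eta\prod_{j=1}^n\frac{\eta+\tau_j}{1+\tau_j},\qquad
 \prod_{j=1}^n\frac{\tau_j}{1+\tau_j}=\frac1{L^2}.
\end{equation}
\end{lemma}
\begin{proof}
Let $M=\bigl(\begin{smallmatrix}D_0&D_{-1}\\D_1&D_0\end{smallmatrix}\bigr)$, so that $\det M=[\eta^L]F_L$. This coefficient vanishes at $z_j=\omega^2z_i$ by \eqref{eq:Ffus}. Its degree and \eqref{eq:F0} then give $\det M=\prod_{i<j}(z_i^2+z_iz_j+z_j^2)$.

Now set all $z_i=1$. With rows and columns ordered by exponent, $M$ is a submatrix of the Toeplitz matrix of $(1+x)^L$, so it is totally nonnegative. The inverse of such a matrix is totally nonnegative after a checkerboard change of signs \cite{An}. The two blocks alternate in this order, so the negative of the lower-left block $(M^{-1})_{21}$ is totally nonnegative. Hence so is $\mathcal T=-D_{-1}(M^{-1})_{21}$, and its eigenvalues $\tau_j$ are real and nonnegative \cite{An}. Multiplying the matrix in \eqref{eq:F} on the right by $M^{-1}$ gives $F_L(\eta)=\eta\det M\det(\eta+\mathcal T)$.

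The second product in \eqref{eq:sumrule} is $F_L'(0)/F_L(1)=\det D_{-1}\det D_1/(\det D_0)^2$. Let $d_c$ be the leading minor of $D_c$ of order $n-1$. Expansion along the first or last row gives
\[
 \det D_0=e_1d_1=e_nd_0,\qquad \det D_1=e_Ld_1,\qquad \det D_{-1}=d_0.
\]
The ratio is $e_L/(e_1e_n)=L^{-2}$. In particular no $\tau_j$ is zero.
\end{proof}

\section{From the loop model to the determinant}\label{sec:loop}
We also use the twisted cylinder, on which the two colours are exchanged across a vertical seam. There one interface runs from end to end. Write $\EE^-$ for its expectation.

\begin{proposition}\label{prop:exact}
If $w=3t^2-2$ and $\eta=(1+t)/2$, then
\[
 \frac12\bigl(\EE\,w^{N_L}+t\,\EE^-w^{N_L}\bigr)=\frac{F_L(\eta)}{F_L(1)}.
\]
Taking the even part in $t$ gives
\begin{equation}\label{eq:exact}
 \EE\,w^{N_L}=\frac{F_L(\eta)+F_L(1-\eta)}{F_L(1)}.
\end{equation}
\end{proposition}

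\subsection{Link patterns and local relations}
Take a punctured disc with boundary points $1,\ldots,L$, each vacant or occupied. A link pattern joins the occupied points in pairs by disjoint arcs. If their number is odd, one of them is joined to the puncture instead. Patterns are taken up to isotopy, and a strand may turn freely at the puncture. Let $V_L$ be their span. Diagrams act by gluing: a strand meeting a vacancy gives zero, and closed loops are erased.

There are nine diagrams with two incoming and two outgoing points. Let $\mathsf O$ be the empty one, $\mathsf S$ the sum of the two with one diagonal strand, and $\mathsf C$ the sum of the other four with one strand. Let $\mathsf V$ consist of two vertical strands, and $\mathsf E$ of a cap and a cup. With $h=\sqrt3/2$, put
\[
 \sR(u)=\sin u\,(\mathsf O+\mathsf S)+h\,\mathsf C+\sin(u+\tfrac\pi3)\mathsf V+\sin(u-\tfrac\pi3)\mathsf E,\qquad
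 \sr(z,z')=\frac{\sR(u)}{h+\sin u}\quad(e^{iu}=z/z').
\]
We regard $\sr(z,z')$ as a crossing of two lines, with $z$ entering on the left. It has simple poles at $z'/z=\omega,\omega^2$. It satisfies the Yang--Baxter equation and $\sr(z',z)\sr(z,z')=1$ \cite[Section~2]{FN}.

Let $\sY$ be the sum of the four diagrams with one incoming and two outgoing points, and $\sY^*$ its mirror image. A subscript gives the position at which a diagram acts. Then
\begin{equation}\label{eq:fusion}
 \sr(\omega z,\bo z)=\tfrac12\sY\sY^*,\qquad
 \sR_2(u-\tfrac\pi3)\sR_1(u+\tfrac\pi3)\sY_2=\sin u\;\sY_1\sR(u).
\end{equation}
The first identity is immediate. The $21$ coefficients of the second reduce to $p+p'=\sin u$ and $pp'+h^2=\sin^2u$, where $p,p'=\sin(u\pm\pi/3)$. Since $(h+p)(h+p')=\sin u\,(h+\sin u)$, a line of $\sr$-crossings passes through $\sY$ without a scalar factor.

Let $T(z)$ be the operator on $V_L$ obtained when a further line crosses the lines $1,\ldots,L$ from the left, with the diagrams $\sR(u_j)$, and closes around the puncture. Here $e^{iu_j}=e^{iv}/z_j$ and $v$ is a free parameter. The operators $\sr_i$ and the cyclic shift intertwine $T$ with the corresponding permutations of $z$. By \eqref{eq:fusion}, $\sY$ intertwines sizes $L-1$ and $L$, up to the factor $\sin u$.

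At each crossing the extra line keeps its occupation with total weight $\sin u_j$, and changes it with weight $h$. Thus all columns of $T$ have the sum
\[
 \Lambda=\prod_j(\sin u_j+h)+\prod_j(\sin u_j-h).
\]
For $z_j=1$ and $v=\pi/3$, each crossing is a pair of lattice triangles, and $T/\Lambda$ adds a random row of sites to a half-cylinder. The even and odd sectors describe the ordinary and twisted cylinders. In each sector one pattern, empty or with a single strand, can be reached from every state in one step. Hence $\Lambda$ is a simple eigenvalue in each sector at this point, and therefore also generically.

\subsection{Lines with parameter $0$ or $\infty$}
As $z/z'\to\infty$, the operator $\sr(z,z')$ simply exchanges the two lines, acting by $\mathsf X=\omega\mathsf V+\bo\mathsf E$ if both are occupied. As $z/z'\to0$ it acts by $\mathsf X^{-1}$. We draw these limits as crossings with the larger parameter on top. This is Kauffman's bracket with loop value $1$, and it respects all three Reidemeister moves.

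We allow two strands of different heights to end at the puncture, using the relation of Roger and Yang \cite{RY}. The two ends are replaced by
\begin{equation}\label{eq:RY}
 (e^{i\pi/6}f+e^{-i\pi/6}f')/\sqrt3.
\end{equation}
Here $f$ joins the upper strand to the lower one by a small arc in the direction of increasing labels, and $f'$ joins them on the other side of the puncture. Three computations make this consistent.
\begin{itemize}
\item A loop around the puncture that crosses one strand has value $\omega+\bo=1$.
\item Since $\mathsf Xf=f$ and $\mathsf Xf'=\omega f'+\bo f$, applying $\mathsf X$ to \eqref{eq:RY} exchanges its coefficients. Thus either end may turn past the other.
\item Take three strands $1,2,3$ of decreasing height, and let $d_i$ be the pattern in which $i$ goes to the puncture. Resolving $1,2$ or resolving $2,3$ gives the same result, $(e^{i\pi/6}(d_1+d_3)-id_2)/\sqrt3$.
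\end{itemize}
Define $J_i^0:V_{L-1}\to V_L$ by inserting a new point $i$ and summing two terms: it is vacant, or it is joined to the puncture below everything else. Define $J_i^\infty$ in the same way with the new strand on top. The first two computations show that these maps intertwine $T$ of size $L-1$ with the limits of $T/\sin u_i$ at $z_i=0,\infty$. The third shows that $J^0$ and $J^\infty$ commute.

\subsection{The polynomial eigenvector}
\begin{lemma}\label{lem:Psi}
There are polynomials $\Psi_L(z)\in V_L$, of degree at most $L-1$ in each variable, and nonzero symmetric polynomials $Z_L(z)$ with the following properties.
\begin{enumerate}
\item[(i)] $T\Psi_L=\Lambda\Psi_L$ for all $v$. For every set of occupied points, the components of $\Psi_L$ with that set sum to $Z_L$.
\item[(ii)] $\Psi_L$ is covariant under the cyclic shift, and $\sr_i(z_i,z_{i+1})\Psi_L(z)=\Psi_L(\ldots,z_{i+1},z_i,\ldots)$.
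\item[(iii)] With $z_i$ omitted from $\Psi_{L-1}$ in the first line,
\begin{gather}
 \Psi_L|_{z_i=0}=\prod_{k\ne i}z_k\;J_i^0\Psi_{L-1},\qquad [z_i^{L-1}]\Psi_L=J_i^\infty\Psi_{L-1},\label{eq:P0}\\
 \Psi_L(\ldots,\bo z,\omega z,\ldots)=z\prod_{k\ne i,i+1}(z+z_k)\;\sY_i\Psi_{L-1}(\ldots,z,\ldots).\label{eq:Pfus}
\end{gather}
\end{enumerate}
\end{lemma}
\begin{proof}
Property (ii) follows from (i) and the symmetry of $Z_L$, because the two sides are eigenvectors with equal sums in each sector.

Let $\Psi_1$ be the sum of the two patterns, and $\Psi_2=z_2J_1^0\Psi_1+z_1J_1^\infty\Psi_1$, so that $Z_2=z_1+z_2$. By \eqref{eq:RY}, $\Psi_2$ satisfies (iii) in both cyclic positions. The cubic $z_1(T-\Lambda)\Psi_2$ in $z_1$ then vanishes at $0,\infty,\omega^{\pm2}z_2$, so it is zero. Let $L\ge3$, and assume the lemma for smaller sizes.

\emph{The prescribed values.} Denote the loci $z_i=0$, $z_i=\infty$ and $z_j=\omega^2z_i$ by $0_i$, $\infty_i$ and $(i,j)$. Restriction to $\infty_i$ means taking the coefficient of $z_i^{L-1}$. On each locus $D$ let $P_D$ be the value required by (ii) and (iii). For $D=(i,j)$, with $z_i=\bo z$, start from \eqref{eq:Pfus} and move line $j$ forward across the lines that lie cyclically between $i$ and $j$. By \eqref{eq:fusion} and (ii) for $\Psi_{L-1}$, one may instead move line $i$ backward.

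The first expression has at most simple poles at $z_k=\omega^2z,-z$, and the second at $z_k=\omega^{-2}z,-z$. The factor $z+z_k$ cancels the only common pole. Thus $P_{(i,j)}$ is a polynomial. It is divisible by $z$, has degree at most $2L-3$ in $z$, and has degree at most $L-1$ in each other variable. The family $P_D$ is covariant under every exchange of adjacent lines other than the fused pair. Each $P_D$ satisfies (i), in the limiting sense at $0$ and $\infty$.

\emph{Compatibility.} Two prescribed values agree on the intersection of their loci in the following cases.

(a) The loci involve disjoint sets of variables. For $0_i,0_j$ and for $\infty_i,\infty_j$ both values vanish. Otherwise, make each fused pair adjacent by exchanges, which are generically invertible on the intersection. The two operations then commute, and their scalar factors agree.

(b) The loci are $(i,j)$ and $(j,k)$, with $i,j,k$ in cyclic order. The third line is not crossed in either construction, so both values vanish by the product in \eqref{eq:Pfus}.

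(c) The loci are $(i,j)$ and $(i,k)$, or $(i,k)$ and $(j,k)$. By reflection it suffices to treat the first pair, with the lines in positions $1,2,3$. We must show that $\sR_2(0)\sY_1\varphi=h\sY_1\varphi$ for $\varphi=\Psi_{L-1}(z,\omega z,\ldots)$. Since $\Psi_{L-1}$ is polynomial, (ii) gives $\sR_1(-\pi/3)\varphi=0$. On the first two points of $\varphi$, this says that the vacant component equals the capped doubly occupied component, and that the two singly occupied components are equal. Now $\sR_2(0)/h$ fixes a vector exactly when its vacant and capped components on points $2,3$ agree. For $\sY_1\varphi$ these are the two equalities just found, according as point $1$ is vacant or occupied.

\emph{Interpolation.} Let $\Phi$ be the Lagrange polynomial in $z_1$ that takes the prescribed values on the $L$ loci $0_1$ and $(1,k)$. It has no pole at $z_j=z_k$, by (c). It has none at $z_k=0$, where $P_{0_1}$ and $P_{(1,k)}$ both vanish. As $z_k\to\infty$, the term of $(1,k)$ is $O(z_k^{L-2})$ and the others are $O(z_k^{L-1})$. So $\Phi$ is a polynomial with the required degrees. It satisfies the exchange relations among positions $2,\ldots,L$. We show in turn that it takes the prescribed values on the following loci.
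\begin{enumerate}
\item On $\infty_k$, $k\ge2$. Both sides have degree at most $L-2$ in $z_1$, and they agree at the $L-1$ remaining nodes by (a).
\item On $(j,k)$, $2\le j<k$. They agree at all $L$ nodes in $z_1$, by (a), (b) and (c).
\item On $0_k$, $k\ge2$. Choose $j\ne1,k$ and use the variable $z_j$. They agree on $\infty_j$ and on the $L-2$ loci that pair $j$, in increasing order, with an index other than $k$. Both vanish at $z_j=0$, by step (2).
\item On $(L,1)$. Use the variable $z_2$. They agree on $0_2$, $\infty_2$ and $(2,k)$ for $2<k<L$ by (a), and on $(1,2)$ by (b). These are $L$ nodes.
\end{enumerate}
By exchange, the last step extends to every $(k,1)$. Hence $z_1(T-\Lambda)\Phi$, of degree at most $L+1$ in $z_1$, has $2L-1\ge L+2$ zeros and vanishes.

The component sums in (i) are equal, because this linear condition holds at the nodes. Their value $Z_L$ is nonzero by \eqref{eq:P0} and symmetric in $z_2,\ldots,z_L$. It therefore satisfies the scalar form of \eqref{eq:Pfus} for every ordered pair. These conditions determine $Z_L$ and are invariant under permutations, so $Z_L$ is symmetric. Thus $\Psi_L=\Phi$ satisfies (i), hence (ii), and hence (iii) in every position.
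\end{proof}

\subsection{Gluing two half-cylinders}
\begin{proof}[Proof of Proposition~\ref{prop:exact}]
Mark a boundary point $o$ between $L$ and $1$. Glue the mirror image of a pattern $\alpha$ to a pattern $\beta$, and let $N$ count the loops that separate $o$ from both punctures. Set $\langle\alpha,\beta\rangle=0$ if the occupations differ. Otherwise set it equal to $w^N$ in the even sector and $tw^N$ in the odd sector. Put
\[
 \Psi_L^*(z)=\prod_iz_i^{L-1}\;\Psi_L(1/z),\qquad \mathcal F_L=2^{-L}\langle\Psi_L^*,\Psi_L\rangle.
\]
This polynomial has degree at most $2L-2$ in each variable, and $\mathcal F_1=\eta$. It is symmetric, because $\sr_i$ is self-adjoint for $i<L$ and the two factors transform by inverse operators.

By (ii) and \eqref{eq:fusion}, we have $\sY_1^*\Psi_L^*=2z\prod_{k\ge3}(z+z_k)\Psi_{L-1}^*$ at $(z_1,z_2)=(\bo z,\omega z)$. So $\mathcal F_L$ satisfies \eqref{eq:Ffus}. It satisfies \eqref{eq:F0} as well, provided that
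\[
 \langle J_1^\infty\alpha,J_1^0\beta\rangle=(1+t)\langle\alpha,\beta\rangle.
\]
The vacant term contributes the $1$. Mirroring reverses crossings, so in the occupied term the new strand runs between the punctures below everything else. All simple arcs between the punctures that avoid $o$ are isotopic, so we may move it off the loops around $o$. In the even sector it contributes $t$. In the odd sector, place it parallel to the old strand. By \eqref{eq:RY} the pair has value $(1+w+\omega+\bo)/3=t^2$, in place of $t$. This proves the identity.

By induction, $\mathcal F_L-F_L$ has $2L-1$ zeros in $z_1$, so it vanishes. At $t=1$ we obtain $Z_L^2=F_L(z;1)$, which is nonzero at $z_i=1$ by Lemma~\ref{lem:real}. At that point, $\Psi_L/Z_L$ lists the laws of the pattern in a half-cylinder conditioned on the occupied edges of its boundary row. In each sector these edges are uniform on $2^{L-1}$ sets, and given them the two halves are independent. This proves the proposition.
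\end{proof}

\section{The Lam\'e equation and the small zeros}\label{sec:lame}
For $\nu\ge0$ define, with continuous arguments vanishing at $\nu=0$,
\begin{equation}\label{eq:Theta}
 \tau(\nu)=\frac{\cosh2\pi\nu}{\sqrt3}-\frac12,\qquad
 \Theta(\nu)=12\nu\log(\kappa L)-\sum_mk_m\arg\Gamma\Bigl(\frac m{12}+i\nu\Bigr).
\end{equation}
On $[0,2\log\log L]$ we have $\Theta'=12\log L+O(\log\log L)$ and $\Theta''=O(1)$. Let $\nu_1<\cdots<\nu_J$ be the solutions of $\Theta(\nu_j)=\pi j$ in $(0,\log\log L]$.

\begin{proposition}\label{prop:zeros}
For large $L$ and each $j\le J$, there is a real $\nu$ with $|\nu-\nu_j|<L^{-1/4}$ and $F_L(-\tau(\nu))=0$.
\end{proposition}

Throughout the proof, $s$ is a complex parameter with
\begin{equation}\label{eq:range}
 |\re s|\le(\log L)^{-1},\qquad (\log L)^{-2}\le\im s\le2\log\log L.
\end{equation}
All estimates are uniform in this range. In it, $|s|^{-1}$, $|L^{\pm s}|$ and $e^{O(1+|s|^2)}$ are at most $L^{o(1)}$.

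\subsection{Symmetries of orders two and three}
Let $\wp$ and $\sigma$ be the Weierstrass functions of the lattice $\mathbb Z+\omega\mathbb Z$. The Lam\'e equation
\[
 m''=(36s^2-\tfrac14)\wp(\lambda)m
\]
has solutions $m_\pm=\lambda^{1/2\pm6s}(1+O(\lambda^6))$, with Wronskian $-12s$. The series in brackets is a function of $\lambda^6$. Its recurrence bounds it by $e^{O(1+|s|^2)}$ on $|\lambda|\le3/4$.

Continue $\mu=(m_+,m_-)^T$ from $(0,1)$ to the triangle with vertices $0,1,\bo$. The equation is invariant under the lattice translations and rotations, so there are matrices $A,B$ with
\begin{equation}\label{eq:AB}
 \mu(1-\lambda)=A\mu(\lambda),\qquad
 \omega^2\mu(\bo+\omega^2\lambda)=B\mu(\lambda),\qquad
 \omega^4\mu(1+\omega^4\lambda)=B^2\mu(\lambda).
\end{equation}
The vectors $\mu(1/2)$ and $\mu'(1/2)$ are eigenvectors of $A$, with eigenvalues $1$ and $-1$. Evaluation at the centre of the triangle shows in the same way that $B$ has eigenvalues $\omega^{\pm2}$. The first two relations give $BA\mu(\lambda)=\omega^2\mu(\bo\lambda)$, so
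\begin{equation}\label{eq:BA}
 A^2=B^3=I,\qquad BA=\diag(ie^{-2\pi is},ie^{2\pi is}).
\end{equation}
In particular $A$ and $B$ have norm at most $L^{o(1)}$.

Put $q_\pm=m_\pm(1/2)m_\pm'(1/2)$ and $Q=\bigl(\begin{smallmatrix}0&q_+\\q_-&0\end{smallmatrix}\bigr)$. This matrix exchanges the eigenlines of $A$, and also those of $BA$. Hence
\begin{equation}\label{eq:Q}
 QA=-AQ,\qquad Q(BA)=-(BA)^{-1}Q,\qquad (QA)B=B^{-1}(QA).
\end{equation}

To compute $q_\pm$, use the variable $X=\wp(1/2)^3/\wp(\lambda)^3$. The equation becomes Fuchsian, with exponents $\frac1{12}\pm s$ at $0$, exponents $0,\frac12$ at $1$, and exponents $0,\frac13$ at $\infty$. Thus
\[
 m_\pm=\wp^{-3\alpha}\,{}_2F_1(\alpha,\alpha+\tfrac13;1\pm2s;X),\qquad\alpha=\tfrac1{12}\pm s.
\]
Gauss's connection formula at $X=1$ \cite{WW} gives, with $c\ne0$ independent of $s$,
\begin{equation}\label{eq:q}
 q_\pm=c\,\wp(1/2)^{\mp6s}\frac{\Gamma(1\pm2s)^2}{\prod_{m=1,5,7,11}\Gamma(\frac m{12}\pm s)},\qquad
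 \wp(1/2)^{1/2}=\int_1^\infty\frac{dp}{\sqrt{p^3-1}}=\frac{\Gamma(1/3)^3}{2^{4/3}\pi}.
\end{equation}
So $Q$ and $Q^{-1}$ also have norm at most $L^{o(1)}$.

\subsection{The functional equation}
From now on let $\phi(x)=(1-ix)^L$; by homogeneity this does not change the zeros of $F_L$ in $\eta$. Consider vector functions $r$ with
\begin{equation}\label{eq:r}
 r(-x)=Ar(x),\qquad\sum_{j=0}^2B^j\phi(\omega^{2j}x)\,r(\omega^{2j}x)=0.
\end{equation}

\begin{lemma}\label{lem:kernel}
If \eqref{eq:r} has a nonzero polynomial solution of degree at most $2L-3$, then $F_L(\eta)=0$ for $\eta=\frac12-\cos(2\pi s)/\sqrt3$.
\end{lemma}
\begin{proof}
Choose a basis in which $B=\diag(\omega^{-2},\omega^2)$, and write $A=S\diag(1,-1)S^{-1}$ with $\det S=1$. Then $\tr BA=-i\sqrt3(S_{11}S_{22}+S_{12}S_{21})$. By \eqref{eq:BA}, $S_{11}S_{22}=\eta$ and $S_{12}S_{21}=\eta-1$. Neither is zero in the range \eqref{eq:range}. After rescaling rows and columns we may therefore take $S=\bigl(\begin{smallmatrix}\eta&\eta-1\\1&1\end{smallmatrix}\bigr)$. The first equation in \eqref{eq:r} says that $r=S(r_0,r_1)^T$ with $r_0$ even and $r_1$ odd. The second says that $r_0+r_1$ lies in the kernel of \eqref{eq:map}.
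\end{proof}

Set
\[
 a(x)=\phi(\omega x)\phi(\omega^2x)=(1+\sqrt3x+x^2)^L,\qquad b(x)=\frac{a(-x)}{a(x)},\qquad g=\frac ra.
\]
Then $b(x)=b(\omega x)b(\bo x)=b(1/x)$, and $|b|\le1$ for $\re x\ge0$. The system \eqref{eq:r} becomes
\begin{equation}\label{eq:g}
 b(x)g(-x)=Ag(x),\qquad g(x)+b(\bo x)Bg(\omega^2x)+b(x)B^2g(\omega^4x)=0.
\end{equation}
On an orbit $\{\omega^jx\}$, the first equation determines three of the six values from the other three. The second then reduces to
\begin{align}
 g(x)+BAg(\bo x)+b(\bo x)B^2Ag(\omega x)&=0,\label{eq:ga}\\
 g(\omega x)+BAg(x)+b(\omega x)B^2g(\bo x)&=0.\label{eq:gb}
\end{align}
Solutions may be multiplied by functions of $x^6$. If $g$ is a solution, then so is
\begin{equation}\label{eq:invert}
 x^{-3}Qg(1/x).
\end{equation}
Indeed, $QA=-AQ$ gives the first equation. By \eqref{eq:Q}, equation \eqref{eq:ga} for this function is $x^{-3}QAB^2$ times \eqref{eq:gb} at $1/x$.

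\subsection{Exact solutions near the origin}
For $|x|<1$ we have $\log b(x)=-4L\sum_{m\text{ odd}}\cos(m\pi/6)x^m/m$. Only exponents $m\equiv\pm1\pmod6$ occur. Separate the two classes by writing
\[
 \log b=-\zeta+\frac{2\pi}{\sqrt3}\delta,\qquad
 \zeta(x)=\zeta_0x(1+O(x^6)),\quad\zeta_0=2\sqrt3L,\quad\delta(x)=O(Lx^5).
\]
We use Hermite's kernel $K(\lambda,x)=e^{-\lambda\zeta(x)}\sigma(\lambda+\delta(x))/\sigma(\lambda)$. For this lattice, the quasi-period of $\sigma'/\sigma$ along $\ell$ is $2\pi\bar\ell/\sqrt3$. Hence, for every sixth root of unity $\ell$,
\begin{equation}\label{eq:K}
 K(\lambda,\ell x)=K(\ell\lambda,x),\qquad K(\lambda+\ell,x)=b(\ell x)K(\lambda,x).
\end{equation}
Define two functions holomorphic in $|x|<1$ by
\[
 g_1(x)=\zeta_0^{3/2}\int_0^1K(\lambda,x)\mu(\lambda)\,d\lambda,\qquad
 g_2(x)=-\tfrac12\zeta_0^{-3/2}x^3\int_0^1K(\lambda,x)\wp'(\lambda)\mu(\lambda)\,d\lambda.
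\]
The integrals are finite parts. Near a lattice point $\ell$ the integrand is a sum of the powers $(\lambda-\ell)^{1/2\pm6s}$ times Laurent series, and we integrate term by term. No exponent is an integer, so affine substitutions and Cauchy's theorem remain valid.

\begin{lemma}\label{lem:local}
Both $g_1$ and $g_2$ solve \eqref{eq:g}. Put
\[
 \mathcal N(x)=\diag(x^{-3/2-6s},x^{-3/2+6s}),\qquad
 u_\pm=\Gamma(\tfrac32\pm6s)\zeta_0^{\mp6s},\qquad \tilde u_\pm=\Gamma(-\tfrac32\pm6s)\zeta_0^{\mp6s}.
\]
For $|x|=L^{-1/2}$ and $|\arg x|\le\pi/6$, with $u=(u_+,u_-)^T$ and $\tilde u=(\tilde u_+,\tilde u_-)^T$,
\begin{equation}\label{eq:G0}
 \mathcal G(x^6):=\mathcal N(x)^{-1}\bigl(g_1(x),\,x^{-6}g_2(x)\bigr)(u,\tilde u)^{-1}=I+O(L^{-1+o(1)}).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:K}, $b(x)K(\lambda,-x)=K(1-\lambda,x)$. The substitution $\lambda\mapsto1-\lambda$ gives the first equation for $g_1$. By \eqref{eq:AB} and \eqref{eq:K}, the three terms of the second equation are the integrals of $\zeta_0^{3/2}K\mu$ along the three sides of the triangle $0,1,\bo$. Their sum is zero. The same proof applies to $g_2$, since $\wp'$ and $x^3$ both change sign under the half-turns and are invariant under the rotations of order three.

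On the stated arc, $\re\zeta\asymp|\zeta|\asymp\sqrt L$ and $\delta=O(L^{-3/2})$. The interval $[1/2,1]$ therefore contributes $O(e^{-c\sqrt L})$. On $|\lambda|\le3/4$ we have $\sigma(\lambda+\delta)/\sigma(\lambda)=1+O(\delta/\lambda)$. Watson's lemma on $[0,1/2]$ gives the leading terms $\mathcal Nu$ and $x^6\mathcal N\tilde u$. The relative error is at most $L^{o(1)}(|\delta\zeta|+|\zeta|^{-6})=L^{-1+o(1)}$. Finally,
$\det(u,\tilde u)=12s(36s^2-\frac14)\tilde u_+\tilde u_-$, so $(u,\tilde u)^{-1}$ has norm at most $L^{o(1)}$.
\end{proof}

\subsection{Matching the two ends}
\begin{proof}[Proof of Proposition~\ref{prop:zeros}]
Let $\Sigma=\{L^{-1/2}\le|x|\le L^{1/2},\ |\arg x|\le\pi/6\}$. In $\Sigma$ we have $|b(\omega^{\pm1}x)|\le1$ and $|b(x)|\le e^{-c\sqrt L}$. Eliminating $g(\bo x)$ from \eqref{eq:ga} and \eqref{eq:gb} gives
\[
 \bigl(I-b(x)B^2(BA)^{-1}B^2A\bigr)g(\omega x)=\bigl(-BA+b(\omega x)B^2(BA)^{-1}\bigr)g(x).
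\]
The matrix on the left is invertible. Hence any value $g(x)$, for $x\in\Sigma$, extends uniquely to a solution on the orbit of $x$, and this extension is holomorphic in $x$. On the lower edge of $\Sigma$ the point $\omega x$ also lies in $\Sigma$, and the relation reads
\begin{equation}\label{eq:edge}
 g(\omega x)=U(x)g(x),\qquad U(x)=-BA+O(e^{-c\sqrt L}).
\end{equation}
Thus a holomorphic function on $\Sigma$ satisfying \eqref{eq:edge} determines a holomorphic solution $r$ of \eqref{eq:r} in the whole annulus.

Write $g(x)=\mathcal N(x)f(y)$, where $y=x^6$. By \eqref{eq:BA}, $\mathcal N(\omega x)=-BA\,\mathcal N(x)$. So \eqref{eq:edge} is a jump condition for $f$ on $[-L^3,-L^{-3}]$, with matrix $I+O(e^{-c\sqrt L})$. Add the jump conditions
\[
 f=\mathcal G(y)f_{\rm in}\quad(|y|=L^{-3}),\qquad
 f=Q\,\mathcal G(1/y)Q^{-1}f_{\rm out}\quad(|y|=L^3),
\]
where $f_{\rm in}$ and $f_{\rm out}$ are holomorphic inside the small circle and outside the large one.

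All jumps of this Riemann--Hilbert problem are $I+O(L^{-1+o(1)})$. The contour has length $O(\log L)$ for the measure $|dy|/|y|$. The Cauchy operators have norm $O(\log L)$ on the corresponding $L^2$ space: their kernel $(1-y/y')^{-1}$ is bounded unless $|y|\asymp|y'|$, and on each dyadic scale the contour consists of a segment and at most one circle. A Neumann series \cite{De} therefore gives a matrix solution $\mathcal Y$, holomorphic in $s$, with
\[
 \mathcal Y(\infty)=I,\qquad\mathcal Y(0)=I+O(L^{-1+o(1)}).
\]

Take the vector solution $\mathcal YQu$, and suppose that
\begin{equation}\label{eq:quant}
 \det\bigl(u,\mathcal Y(0)Qu\bigr)=0.
\end{equation}
Then $f_{\rm in}=\alpha(y)u+y\beta(y)\tilde u$ with $\alpha,\beta$ holomorphic. By \eqref{eq:G0}, $g=\alpha g_1+\beta g_2$ on the inner arc of $\Sigma$. By uniqueness on each orbit, this holds on the whole inner circle, so $g$ continues to the disc. Since $f_{\rm out}(\infty)=Qu$, the same argument with \eqref{eq:invert} continues $g$ to $\infty$, where it is $O(x^{-3})$. The $L^2$ boundary values match on all arcs, so $r=ag$ is entire. It is a nonzero polynomial of degree at most $2L-3$, and Lemma~\ref{lem:kernel} applies.

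It remains to solve \eqref{eq:quant}. We have $\det(u,Qu)=q_-u_+^2-q_+u_-^2$. Put $H(s)=u_+^2/q_+$. By \eqref{eq:q} and the multiplication formula for $\Gamma(\frac32+6s)$ and $\Gamma(1+2s)$,
\[
 H(s)=c'(\kappa L)^{-12s}\prod_m\Gamma\Bigl(\frac m{12}+s\Bigr)^{k_m},
\]
with $k_m$ and $\kappa$ as in \eqref{eq:km} and \eqref{eq:Xi}. After division by $q_+u_-^2$, equation \eqref{eq:quant} at $s=i\nu$ reads
\[
 e^{-2i\Theta(\nu)}-1+O(L^{-1/2})=0.
\]
Rouch\'e's theorem gives a solution in $|\nu-\nu_j|<L^{-1/4}$. There $F_L(-\tau(\nu))=0$, and Lemma~\ref{lem:real} forces $\nu$ to be real.
\end{proof}

\section{Summation over the zeros and the cylinder amplitude}\label{sec:sum}
The numbers $\nu_j$ have spacing of order $1/\log L$, so Proposition~\ref{prop:zeros} supplies $J$ distinct zeros. Number them so that they are $-\tau_1,\ldots,-\tau_J$.

\begin{lemma}\label{lem:sum}
For fixed $0\le\theta<1/2$,
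\begin{equation}\label{eq:located}
 \prod_{j=1}^J\frac{\eta(\theta)+\tau_j}{1+\tau_j}\sim\frac{\Xi(\theta)}{\Xi(1/12)}(\kappa L)^{1/12-12\theta^2}.
\end{equation}
\end{lemma}
\begin{proof}
Let
\[
 f_\theta(\nu)=\log\frac{\eta(\theta)+\tau(\nu)}{\eta(0)+\tau(\nu)}=\log\frac{\cosh2\pi\nu+\cos2\pi\theta}{\cosh2\pi\nu+1}.
\]
This even function and its derivatives are $O(e^{-2\pi|\nu|})$. Apply the trapezoidal rule in the variable $j=\Theta(\nu)/\pi$. Its error is bounded by the total variation of $\pi f_\theta'/\Theta'$, which is $O(1/\log L)$. The integral beyond $\nu_J$ is $o(1)$. Therefore
\begin{equation}\label{eq:trap}
 \sum_{j=1}^Jf_\theta(\nu_j)=\frac1{2\pi}\int_{\mathbb R}f_\theta\,\Theta'\,d\nu-\log\cos\pi\theta+o(1).
\end{equation}
If $\chi$ is holomorphic and of polynomial growth in $|\re x|\le1/2$, the residue theorem gives
\[
 \int_{\mathbb R}\frac{\sin2\pi\theta}{\cosh2\pi\nu+\cos2\pi\theta}
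 \bigl(\chi(\tfrac12+i\nu)-\chi(-\tfrac12+i\nu)\bigr)d\nu=\chi(\theta)-\chi(-\theta).
\]
The kernel here is $-\partial_\theta f_\theta/2\pi$. Use $\chi(x)=x$, and then $\chi(x)=(G'/G)(\frac{m+6}{12}+x)$, for which the difference in brackets is $(\Gamma'/\Gamma)(\frac m{12}+i\nu)$. Integration in $\theta$ shows that \eqref{eq:trap} equals
\[
 -12\theta^2\log(\kappa L)+\log\frac{\Xi(\theta)}{\Xi(0)}+o(1).
\]
Replacing $\nu_j$ by the exact positions costs $O(JL^{-1/4})=o(1)$. Since $\eta(1/12)=1$, subtracting the case $\theta=1/12$ proves \eqref{eq:located}.
\end{proof}

\begin{lemma}\label{lem:Xi}
We have $\Xi(5/12)/\Xi(1/12)=\kappa^2$.
\end{lemma}
\begin{proof}
Encode a product $\prod G(m/12)^{c_m}$ by $\sum c_mX^m$. The Barnes factors in the ratio have the code
\[
 (X^{11}+X-X^7-X^5)\sum_mk_mX^m=(X^{12}-1)(-X^2-2X^4-2X^6+2X^7+3X^{10}-2X^{11}+2X^{12}).
\]
The factor $X^{12}-1$ turns $G$ into $\Gamma$. The ratio is therefore
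\[
 \cot\frac\pi{12}\cdot\frac{\Gamma(5/6)^3\,\Gamma(7/12)^2}{\pi\,\Gamma(1/6)\,\Gamma(1/3)^2\,\Gamma(11/12)^2}.
\]
The reflection and duplication formulas give $\Gamma(1/6)\Gamma(5/6)=2\pi$ and
\[
 \frac{\Gamma(7/12)}{\Gamma(11/12)}=\frac{2^{5/6}\Gamma(1/6)\sin(\pi/12)}{\sqrt\pi},\qquad
 \Gamma(5/6)=\frac{2^{4/3}\pi^{3/2}}{\sqrt3\,\Gamma(1/3)^2}.
\]
The ratio reduces to $2^{10/3}\pi^2/(3\Gamma(1/3)^6)=\kappa^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cyl}]
Since $\eta(5/12)=0$, the last two lemmas give $\prod_{j\le J}\tau_j/(1+\tau_j)\sim L^{-2}$. By \eqref{eq:sumrule}, the same product over $j>J$ tends to $1$. All $\tau_j$ are positive, so
\[
 \sum_{j>J}\frac1{1+\tau_j}\longrightarrow0.
\]
For each fixed $\eta$, the factors $1+(\eta-1)/(1+\tau_j)$ with $j>J$ therefore have product $1+o(1)$. Thus $F_L(\eta(\theta))/F_L(1)$ is $(1+o(1))\eta(\theta)$ times the right side of \eqref{eq:located}, for all $0\le\theta<1/2$. In \eqref{eq:exact} we have $w=2\cos4\pi\theta$ and $1-\eta(\theta)=\eta(\frac12-\theta)$. For $\theta<1/4$ the second term is of lower order.
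\end{proof}

\section{Passage to the plane and the main theorem}\label{sec:plane}
\subsection{The continuum input}
Besides the FKG inequality and the RSW estimates, we use four known results.

First, the interface loops in the plane converge to full-plane $\mathrm{CLE}_6$ \cite{CN}, which is M\"obius invariant \cite{GMQ}. The loops on the cylinder have the same limit after the map $z\mapsto e^{2\pi iz/L}$. To see this, cut a bounded part of the cylinder into four vertical strips. Their limits are independent. The union of two adjacent strips is simply connected, so the limit there is the conformal image of the planar limit. It is a function of the limits in the two strips, by the factorization theorem of \cite{SS} and the equivalence of the crossing and loop descriptions \cite{GPS,HS}. The joint law on the four overlapping unions is therefore the planar one, and the loops are recovered by matching their arcs in the overlaps.

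Second, in the limit an interface crosses an annulus with ratio of radii $\rho$ with probability $\rho^{1/4+o(1)}$ \cite{SW}.

Third, Cardy's formula \cite{Car} for the probability $p(\rho)$ of an open crossing of that annulus was proved in \cite{SXZ}:
\begin{equation}\label{eq:annulus}
 p(\rho)=\sqrt{\frac32}\,\rho^{5/48}\prod_{k\ge1}\frac{(1-\rho^{6k})(1-\rho^{3k/2})}{(1-\rho^{2k})(1-\rho^{3k})}.
\end{equation}

Fourth, let $\gamma_0$ be the outermost $\mathrm{CLE}_6$ loop that surrounds $0$ but not $1$, and $\gamma_1$ the outermost one that surrounds $1$ but not $0$. Let $\rho_0,\rho_1$ be their conformal radii seen from $0$ and $1$, and put
\[
 M_1(\Delta)=\EE\,\rho_0^{-\Delta},\qquad M_2(\Delta)=\EE\,(\rho_0\rho_1)^{-\Delta}.
\]
For $-1/4<a<0$ and $\Delta=a(a-1)/3$, the imaginary DOZZ formula of \cite{ACSW} gives
\begin{equation}\label{eq:dozz}
 \frac{M_1(\Delta)^2}{M_2(\Delta)}=\frac{[1+a]^2[2-a]^2[2+a]^4}{[1+2a]\,[2+2a]\,[1]\,[2]^5},
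\end{equation}
where
\[
 \log[x]=\int_0^\infty\left(\frac{(5-2x)^2}{24}e^{-t}-\frac{\sinh^2((5-2x)t)}{\sinh4t\,\sinh6t}\right)\frac{dt}t.
\]
Here $[x]$ is $\Upsilon_{\sqrt{2/3}}(x/\sqrt6)$, up to a Gaussian factor that cancels in \eqref{eq:dozz}. This is \cite[Theorem~1.5]{ACSW} with $(\hat\alpha_1,\hat\alpha_2,\hat\alpha_3)=(a/\sqrt6,0,0)$. That theorem is phrased in terms of nesting constants and proved through these moments. The two differ by one factor for each point, which cancels in the ratio. As $a\downarrow-1/4$ we have $\Delta\uparrow5/48$, and \eqref{eq:dozz} tends to $e^{\mathcal I}$.

\subsection{Removing the microscopic neighbourhood}
Let $\DD_r$ be the set of sites with $|y|<r$. For a nonempty connected set $S\subset\DD_r$, let $\mathcal A_S$ be the event that $S$ is open and is joined by an open path to the complement of $\DD_R$. We recall a standard coupling, used in \cite{GPS,Ca}.

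\begin{lemma}\label{lem:couple}
For two such sets $S,S'$, the laws $\PP(\cdot\mid\mathcal A_S)$ and $\PP(\cdot\mid\mathcal A_{S'})$ can be coupled as follows. With probability $1-O((r/R)^c)$, the configurations share an open circuit around $\DD_r$ in $\DD_R$ and agree outside it.
\end{lemma}
\begin{proof}
Sample both configurations and an unconditioned one site by site, using common uniform variables. By FKG, a site open in the unconditioned configuration is open in the other two. Reveal $\DD_r$ and its neighbours, and then the neighbours of every revealed site that is closed in the unconditioned configuration. By RSW, with the stated probability this stops inside $\DD_R$ at a common open circuit. Outside the circuit both conditionings reduce to the same event, that the circuit is joined to the complement of $\DD_R$.
\end{proof}

Let $L=\lfloor|x|\rfloor$, $R=L/3$ and $r=\varepsilon L$. Let $W(S)$ be the probability, on the cylinder, that $S$ is open and its cluster contains a noncontractible circuit. Thus $W(\{0\})=\frac12\PP(N_L=0)$. Let $W(S,S')$ be the probability, in the plane, that $S$ and $x+S'$ lie in one open cluster. Apply the lemma near one point in the first case and near both points in the second. The conditional probabilities are bounded below by RSW and FKG, so
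\begin{equation}\label{eq:ratio}
 \frac{W(S)}{\PP(\mathcal A_S)}=(1+O(\varepsilon^c))\frac{\PP(N_L=0)}{2\pi_1(R)},\qquad
 \frac{W(S,S')}{\PP(\mathcal A_S)\PP(\mathcal A_{S'})}=(1+O(\varepsilon^c))\frac{\PP(0\leftrightarrow x)}{\pi_1(R)^2}.
\end{equation}

\subsection{The two amplitudes}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\varrho_x=2\PP(0\leftrightarrow x)/\PP(N_L=0)^2$. By RSW and FKG it is bounded away from $0$ and $\infty$. Pass to a subsequence along which $x/|x|$ converges and $\varrho_x\to\varrho$.

On the cylinder, let $\gamma$ be the outermost contractible loop around the origin, when there is one. In the plane, define $\gamma_0,\gamma_1$ as above for the sites $0,x$. Let $\ell$ be a dual loop around $0$ whose outer layer of sites $S$ lies in $\DD_r$, and let $c(\ell)$ be the probability that its inner layer is closed. We have $\gamma=\ell$ exactly when $\ell$ is an interface and the cluster of $S$ contains a noncontractible circuit. Similarly, two such interfaces around $0$ and $x$ are $\gamma_0,\gamma_1$ exactly when their outer layers lie in one cluster. These connection events do not depend on the sites inside the loops. Allowing for both colours,
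\[
 \PP(\gamma=\ell)=2c(\ell)W(S),\qquad
 \PP(\gamma_0=\ell,\ \gamma_1=x+\ell')=2c(\ell)c(\ell')W(S,S').
\]
Hence \eqref{eq:ratio} gives
\begin{equation}\label{eq:factor}
 \PP(\gamma_0=\ell,\ \gamma_1=x+\ell')=(1+O(\varepsilon^c))\,\varrho_x\,\PP(\gamma=\ell)\,\PP(\gamma=\ell').
\end{equation}
The marked points lie on no limiting loop, so these three loops converge, together with their conformal radii. The two-sided bound \eqref{eq:factor} therefore holds for the limiting laws, on loops inside the open disc of radius $\varepsilon$. On the cylinder of circumference $1$, the conformal radius of $\gamma$ has the law of $\rho_0/2\pi$.

We integrate the product of the conformal radii to the power $-\Delta$, and must bound the part from larger loops. The event $\rho_i<t$ forces a monochromatic arm from radius $t$ to radius $1/3$ around the point $i$. If also $\gamma_i$ leaves a fixed small disc, it forces an interface to cross from radius $t$ to the boundary of that disc. The arm events around the two points are independent. Conversely, an open circuit around $0$ within distance $t$, joined to an open circuit around both points, forces $\rho_0\le t$. By RSW, FKG and \eqref{eq:annulus}, it follows that $\PP(\rho_0<t)\asymp t^{5/48}$, so $M_1(\Delta)\asymp(5/48-\Delta)^{-1}$.

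Since $1/4>5/48$, loops that leave the small discs contribute $O_\varepsilon(1)$ to $M_1$ and $O_\varepsilon(M_1)$ to $M_2$. Thus
\[
 M_2(\Delta)=(1+O(\varepsilon^c))\,\varrho\,(2\pi)^{2\Delta}M_1(\Delta)^2+O_\varepsilon(M_1(\Delta)).
\]
Let $\Delta\uparrow5/48$ and then $\varepsilon\downarrow0$. By \eqref{eq:dozz}, $\varrho=(2\pi)^{-5/24}e^{-\mathcal I}$ for every subsequence. Theorem~\ref{thm:cyl} now gives $\PP(0\leftrightarrow x)\sim C_2|x|^{-5/24}$.

Finally, take $S=S'=\DD_r$ in \eqref{eq:ratio}. The complement of the two discs is M\"obius equivalent to an annulus whose ratio of radii is $\varepsilon^2(1+O(\varepsilon^2))$. Therefore
\[
 \lim_{x\to\infty}\frac{\PP(0\leftrightarrow x)}{\pi_1(L/3)^2}
 =\lim_{\varepsilon\to0}\frac{p(\varepsilon^2)}{p(3\varepsilon)^2}=\sqrt{\frac23}\;3^{-5/24}.
\]
This gives $\pi_1(R)^2\sim\sqrt{3/2}\,C_2R^{-5/24}$ for $R\in\frac13\mathbb Z$, and monotonicity extends it to all $R$.
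\end{proof}

\appendix
\section{Checks at small sizes}
These checks are not used in the proofs. From \eqref{eq:F},
\[
 F_2=\eta(3\eta+1),\qquad F_3=9\eta(3\eta^2+5\eta+1),\qquad F_4=9\eta(81\eta^3+462\eta^2+417\eta+64).
\]
Formula \eqref{eq:exact} gives $\PP(N_3=1)=19/108$. Directly, if a row of three sites is not monochromatic, its arc in a half-cylinder encloses the minority site with probability $5/9$. Hence $\PP(N_3=1)=\frac14(\frac59)^2+\frac12(\frac49)^2$, which is the same number.

For $L=2,3,4$, the values of $\Theta$ at the smallest $\tau_j$ are approximately $3.07$, $3.13$ and $3.14$. The values of $L^{5/48}F_L(\eta(1/8))/F_L(1)$ are approximately $0.9091$, $0.9070$ and $0.9064$, to be compared with $C_0\approx0.9062$. In the plane, $\PP(0\leftrightarrow x)=1/4$ at $|x|=1$, to be compared with $C_2\approx0.2507$.

\end{document}
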